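\documentclass[preprint,12pt]{elsarticle}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hk}{\mathcal{H}_k}
\newcommand{\Sl}{\mathcal{S}_\lambda}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}
\begin{frontmatter}
\title{Isolated singularities of sign-changing $p$-harmonic functions:\\ principal parts, a continuum of orders, and universality}
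\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $p$-harmonic functions near an isolated singular point $\zeta\in\{0,\infty\}$ of $\R^d$, with no assumption on their sign. For every $d\ge3$ we show that a singularity of bounded order has a unique principal part if $p$ is close to $2$. The principal parts are parametrized by spherical harmonics, and dilations act on them by a flow. We then prove that these flows are universal: up to an arbitrarily small $C^1$ error, every smooth flow on a closed manifold occurs among them, once $d$ is large and $p\ne2$ is close enough to $2$. Consequently, in all large dimensions there are isolated singularities with no homogeneous blow-up, the orders of poles fill an interval, and a pole need not have an order. In fact, every growth profile whose logarithmic slope stays in a certain interval is realized. None of this happens for $p=2$ or for $d=2$.
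\end{abstract}
\end{frontmatter}

\section{Introduction}\label{sec:intro}

This paper concerns the behavior of solutions of the $p$-Laplace equation
\begin{equation}\label{eq:pl}
\Delta_p u:=\diver(|\nabla u|^{p-2}\nabla u)=0
\end{equation}
in a punctured neighborhood of $\zeta=0$ or $\zeta=\infty$ in $\R^d$, when $u$ is allowed to change sign. We write $M_u(r):=\max_{|x|=r}|u(x)|$, and $f\asymp g$ means that $f/g$ lies between two positive constants.

\begin{definition}
A solution $u$ has \emph{order} $\alpha$ at $\zeta$ if $\log M_u(r)/\log r\to\alpha$ as $r\to\zeta$. A \emph{blow-up} of $u$ at $\zeta$ is a locally uniform limit in $\R^d\setminus\{0\}$ of functions $u(r_nx)/M_u(r_n)$ with $r_n\to\zeta$. A function $v$ is \emph{homogeneous} if $v(rx)=r^\alpha v(x)$ for some $\alpha$ and all $r>0$.
\end{definition}

The linear case shows what one might expect.

\begin{example}\label{ex:harm}
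Let $d\ge3$, and let $\Hk$ be the space of homogeneous harmonic polynomials of degree $k$. Call an integer $\lambda$ \emph{admissible} if either $\lambda=k\ge1$, or $\lambda=2-d-k$ with $k\ge0$. For $a\in\Hk$ the function
$$\hat a(x):=|x|^{\lambda-k}a(x)$$
is harmonic and homogeneous of degree $\lambda$. A nonzero harmonic function which is bounded by a power of $|x|$ near $\zeta$ is asymptotic to a constant or to one of these functions. So it has an order, the orders form a discrete set, and the blow-up is unique and homogeneous.
\end{example}

For $p\ne2$ this picture is known to persist in two situations. The first is that of positive solutions, where the leading term is a constant or the fundamental solution. This is due to Serrin \cite{Ser} and to Kichenassamy and V\'eron \cite{KV}. Fraas and Pinchover \cite{FP} extended it to equations with a potential; see also \cite{GP,Hou}. The second is the plane, where sign-changing singularities were classified by Manfredi \cite{Man} and Janfalk \cite{Jan}, and critical points by Aronsson \cite{Aro}; see also \cite{Zh}. For $d\ge3$ many homogeneous solutions have been constructed (for example in \cite{PV,KS}). To our knowledge it was not known, for any $p\neq 2$, whether they describe all singularities of finite order.

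Our main result shows that they do not.

\begin{theorem}\label{thm:main}
There is $d_0$ such that for every $d\ge d_0$ there exist $k\ge2$ and $\eps_0>0$ with the following property. Let $0<|p-2|<\eps_0$, and let $\lambda=2-d-k$ or $\lambda=k$. Then there is an interval $I\subset[\lambda-\frac12,\lambda+\frac12]$ of positive length such that, for every Lipschitz function $\Phi:\R\to\R$ with $\Phi'\in I$ a.e., some $p$-harmonic function $u$ in $\R^d\setminus\{0\}$ satisfies
$$M_u(r)\asymp e^{\Phi(\log r)}\qquad 0<r<\infty,$$
and has no homogeneous blow-up at $0$ or at $\infty$. If $\lambda=k$, then $u$ is $p$-harmonic in all of $\R^d$.
\end{theorem}

Theorem~\ref{thm:main} follows from a general statement about the action of dilations. For admissible $\lambda$, let $\Sl$ be the set of $p$-harmonic functions in $\R^d\setminus\{0\}$ that are bounded by a constant multiple of $\max\{|x|^{\lambda-1/2},|x|^{\lambda+1/2}\}$, with the topology of locally uniform convergence.

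\begin{theorem}\label{thm:univ}
Let $X$ be a smooth vector field and $R$ a smooth function on a closed manifold $\M$, and let $\delta>0$. There is $d_0$ such that for every $d\ge d_0$ there exist $k\ge2$ and $\eps_0>0$ with the following property. Let $0<|p-2|<\eps_0$, and let $\lambda=2-d-k$ or $\lambda=k$. Then there are $\tilde X,\tilde R$ within $\delta$ of $X,R$ in $C^1(\M)$, constants $c_0,c_1,c_2$ with $c_1c_2\ne0$, and a continuous family $\{u^\theta\}_{\theta\in\M}\subset\Sl\setminus\{0\}$ of pairwise nonproportional functions, such that
\begin{equation}\label{eq:univ}
u^\theta(e^tx)=\exp\Big(c_0t+c_1\int_0^t\tilde R(\varphi_{c_2\tau}\theta)\dd\tau\Big)\,u^{\varphi_{c_2t}\theta}(x)\qquad \theta\in\M,\ t\in\R,\ x\neq0,
\end{equation}
where $\varphi_t$ is the flow of $\tilde X$.
\end{theorem}

Our last theorem identifies the part of Example~\ref{ex:harm} that survives. It holds in every dimension $d\ge3$, and says that the correct principal parts are the elements of $\Sl$.

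\begin{theorem}\label{thm:class}
Let $d\ge3$ and let $\lambda$ be admissible. There is $\eps_0>0$ such that the following holds for $0<|p-2|<\eps_0$.
\begin{enumerate}
\item[(i)] $\Sl$ is homeomorphic to $\Hk$.
\item[(ii)] Let $u$ be $p$-harmonic in a punctured neighborhood of $\zeta$, and let $u=O(\max_\pm|x|^{\lambda\pm1/2})$ as $x\to\zeta$. Then either $u=O(\min_\pm|x|^{\lambda\pm1/2})$ as $x\to\zeta$, or there is a unique $v\in\Sl\setminus\{0\}$ such that
\begin{equation}\label{eq:principal}
M_{u-v}(r)=O\big(e^{-|\log r|/(2d+2)}M_v(r)\big)\qquad\text{as }r\to\zeta.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remarks}
1. Suppose that $u=O(|x|^{-K})$ near $0$ and that $|p-2|$ is small in terms of $d$ and $K$. Applying (ii) to successive values of $\lambda$, we see that either $u$ has a principal part, or $u=O(|x|^{5/2-d})$. In the latter case $u$ is bounded, by comparison with the fundamental solution.

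2. All three theorems require $p$ to be close to $2$, and the dimension $d_0$ is not explicit. We do not treat small dimensions in Theorem~\ref{thm:main}; see Conjecture~\ref{conj}.

3. Perturbation from $p=2$ around quadratic harmonic polynomials was recently used in \cite{LL,Sharp} to study regularity, and in \cite{ACP} to construct homogeneous solutions. The idea of realizing a dense set of vector fields on invariant manifolds comes from the theory of parabolic equations \cite{DP,Vak}. There one chooses a nonlinearity, coefficients or a domain. Equation \eqref{eq:pl} offers no such freedom, and we choose instead a group of symmetries.
\end{remarks}

The paper is organized as follows. Section~\ref{sec:prel} contains linear estimates. In Section~\ref{sec:global} we parametrize $\Sl$ by $\Hk$ and show that dilations act by a $C^1$ vector field which has an explicit limit as $p\to2$. Theorem~\ref{thm:class} is proved in Section~\ref{sec:asymp}. In Section~\ref{sec:sym}, which is the core of the paper, we compute the limiting field on certain invariant subspaces. Theorems~\ref{thm:univ} and \ref{thm:main} are proved in Sections~\ref{sec:univ} and \ref{sec:main}. Section~\ref{sec:app} contains applications and a conjecture.

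\section{Preliminaries}\label{sec:prel}

Until the end of Section~\ref{sec:asymp} we fix $d\ge3$ and an admissible $\lambda$. The number $\eps:=p-2\ne0$ is small in terms of $d$ and $\lambda$, and $C$ denotes constants depending only on $d$ and $\lambda$. We put
$$S:=\{|x|=1\},\quad \Omega_j:=\{e^{-j}<|x|<e^j\},\quad q:=2d,\quad s:=\frac{2d}{d+1},\quad c:=2\lambda+d-2 .$$
Note that $|c|\ge1$. Integration against the standard Gaussian measure is denoted by $\E$. We give $\Hk$ the inner product $\langle a,b\rangle:=\E[ab]$, which is a multiple of that of $L^2(S)$, and we let $\Pi:L^2(S)\to\Hk$ be the orthogonal projection. Fix $\chi\in C_0^\infty(-1,1)$ with $\int\chi=1$, and define
$$u_t(x):=e^{-\lambda t}u(e^tx),\qquad a_u(t):=\int\chi(\tau)\,\Pi(u_{t+\tau}|_S)\dd\tau .$$
Since $a_{\hat a}\equiv a$, we have
\begin{equation}\label{eq:adot}
|\dot a_u(t)|\le C\|u_t-\hat a_u(t)\|_{L^1(\Omega_1)} .
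\end{equation}

Let $N[u]:=|\nabla u|^{-2}D^2u\,\nabla u\cdot\nabla u$, with $N[u]:=0$ where $\nabla u=0$. We use two known facts. First, for small $|\eps|$, a $p$-harmonic function in the ball $B_2$ satisfies
\begin{equation}\label{eq:reg}
\|u\|_{W^{2,q}(B_1)}\le C\|u\|_{L^2(B_2)},\qquad \Delta u=-\eps N[u]\quad\text{a.e.}
\end{equation}
This is the Calder\'on--Zygmund estimate applied to the usual regularized solutions, for which $|\Delta u|\le|\eps||D^2u|$ (cf. \cite{MRS}). Second, a $C^1$ function which is $p$-harmonic in $\{\nabla u\ne0\}$ is $p$-harmonic. Indeed, by \cite{JLM}, $p$-harmonic functions coincide with the viscosity solutions defined using only test functions whose gradient does not vanish at the touching point.

For $(m,r)=(2,q)$ or $(1,s)$, put
$$\|u\|_{m,r}:=\sup_{t\in\R} e^{-3|t|/4}\|u_t\|_{W^{m,r}(\Omega_1)},\qquad \|f\|'_{m,r}:=\sup_{t\in\R} e^{-3|t|/4}\|e^{2t}f_t\|_{W^{m-2,r}(\Omega_1)} .$$
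The following lemma is of a standard type (cf. \cite{LM}).

\begin{lemma}\label{lem:lin}
If $\|f\|'_{m,r}<\infty$ and $a\in\Hk$, then there is a unique $u$ with $\|u\|_{m,r}<\infty$, $\Delta u=f$ in $\R^d\setminus\{0\}$, and $a_u(0)=a$. Moreover, $\|u-\hat a\|_{m,r}\le C\|f\|'_{m,r}$.
\end{lemma}

\begin{proof}
Regard $u_t|_S$ as a function on $\R\times S$. On spherical harmonics of degree $l$ the Laplacian becomes $(\partial_t+\lambda-l)(\partial_t+\lambda+d-2+l)$. For $l\ne k$ both characteristic roots are nonzero integers, and for $l=k$ the operator is $\partial_t(\partial_t+c)$. This gives uniqueness. It also gives existence for the component in $\Hk$, by inverting $\partial_t+c$ and integrating once.

On the complement of $\Hk$, the Fourier transform shows that the operator is invertible from $e^{\mu t}H^{2-d}$ to $e^{\mu t}H^{-d}$ for $|\mu|<1$. By a shift of contour, the inverses agree on compactly supported data. Split the right-hand side into pieces supported in $|t-i|\le1$, $i\in\mathbb Z$. Taking $\mu=\pm7/8$, we see that the solution for the $i$-th piece decays like $e^{-7|t-i|/8}$. Summation over $i$ and the interior $L^r$ estimates complete the proof.
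\end{proof}

Our solutions will have large critical sets, so $N$ cannot be treated as a smooth perturbation. The next lemma controls the degeneracy. Say that $u$ is \emph{good at scale $t$} if $u_t$ is $p$-harmonic in $\Omega_4$, $a_u(t)\ne0$, and $\|u_t-\hat a_u(t)\|_{C^1(\Omega_4)}\le\delta_0|a_u(t)|$. Here $\delta_0=\delta_0(d,\lambda)$ is fixed in the following proof, in which the passage from doubling to Muckenhoupt weights follows \cite{GL}.

\begin{lemma}\label{lem:weight}
There are $\beta,r_0>0$, depending only on $d$ and $\lambda$, such that if $u$ is good at scale $0$, then
\begin{equation}\label{eq:weight}
\frac1{|B|}\int_B|\nabla u|^{-\beta}\le C\big(\sup_B|\nabla u|\big)^{-\beta}
\end{equation}
for all balls $B$ centered in $\Omega_2$ of radius at most $r_0$. Moreover, $\int_{\Omega_2}|\nabla u|^{-\beta}\le C|a_u(0)|^{-\beta}$.
\end{lemma}

\begin{proof}
Let $I(r):=\int_{B_r(x)}|\nabla u|^2$, and let $K>1$ not be an integer. We claim that if $|\eps|$ is small in terms of $d$ and $K$, and $u$ is $p$-harmonic in $B_{4r}(x)$, then
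\begin{equation}\label{eq:doub}
I(4r)\le KI(2r)\quad\Longrightarrow\quad I(2r)\le KI(r).
\end{equation}
Otherwise, take counterexamples with $\eps\to0$, normalized so that $r=1$, $I(2)=1$ and the mean over $B_4$ is zero. By \eqref{eq:reg}, a subsequence converges in $C^1_{\rm loc}(B_4)$ to a harmonic function with $I(4)\le K$, $I(2)=1$ and $I(1)\le1/K$. For this function $I(r)=\sum_l\gamma_lr^{d+2l}$ with $\gamma_l\ge0$, and equality holds in the Cauchy--Schwarz inequality $I(2)^2\le I(1)I(4)$. So the sum has a single term and $K=2^{d+2l}$, a contradiction.

Now let $u$ be good at scale $0$, with $|a_u(0)|=1$, and let $r_1:=1/100$. The gradient of $\hat a$ vanishes on no open set if $a\ne0$. By compactness, for small $\delta_0$ we have $I(r_1)\ge1/C$ and $I(2r_1)\le C$ for all $x\in\Omega_3$. Iterating \eqref{eq:doub}, we find that $|\nabla u|^2$ is doubling on all small balls $B$ centered in $\Omega_3$. Then \eqref{eq:reg} and Poincar\'e's inequality give $\sup_B|\nabla u|^2\le C|B|^{-1}\int_B|\nabla u|^2$. A weight satisfying a reverse H\"older inequality satisfies a Muckenhoupt condition, with controlled exponent and constant \cite{CF}. This gives \eqref{eq:weight}. The last assertion follows by covering $\Omega_2$ with balls of radius $r_0$.
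\end{proof}

Let $\mathcal A(\eta):=|\eta|^\eps\eta$. Given $u$ and $v$, put
$$A:=\int_0^1D\mathcal A\big(\tau\nabla u+(1-\tau)\nabla v\big)\dd\tau .$$
Call $h$ an \emph{$A$-solution} if $h\in W^{1,s}_{\rm loc}$, $A\nabla h\cdot\nabla h\in L^1_{\rm loc}$ and $\diver(A\nabla h)=0$. If $u$ and $v$ are $p$-harmonic, then $u-v$ is an $A$-solution.

\begin{lemma}\label{lem:diff}
Let $u$ and $v$ (possibly equal) be good at all scales $|t|\le2$. Then every $A$-solution $h$ in $\Omega_2$ satisfies $\|\Delta h\|_{W^{-1,s}(\Omega_1)}\le C|\eps|\,\|h\|_{W^{1,s}(\Omega_2)}$.
\end{lemma}

\begin{proof}
We may assume that $|a_u(0)|+|a_v(0)|=1$. Define $\mathsf m$, $\varrho$ and the matrix $K$ by
$$\mathsf m(x):=|x|^{\lambda-1}\big(|a_u|+|a_v|\big)(\log|x|),\qquad \varrho:=\frac{|\nabla u|+|\nabla v|}{\mathsf m},\qquad A=\mathsf m^\eps(\mathrm{Id}+\eps K).$$
By \eqref{eq:adot} and Lemma~\ref{lem:weight}, in $\Omega_2$ we have $|\log\mathsf m|+|\nabla\log\mathsf m|+\varrho\le C$ and $\int\varrho^{-\beta}\le C$. Recall that $\int_0^1|\tau\eta+(1-\tau)\eta'|^{-1/2}\dd\tau\le C$ when $|\eta|+|\eta'|=1$. Hence the eigenvalues of $A$ are comparable to $\varrho^\eps$, and $|K|\le C(1+|\log\varrho|)(1+\varrho^\eps)$. So for small $|\eps|$ the functions $K$, $\varrho^{\eps/2}$ and $(1+|K|)\varrho^{-\eps/2}$ have $L^{2d}(\Omega_2)$ norms at most $C$.

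Inequality \eqref{eq:weight} also holds for $|\nabla u|+|\nabla v|$, so $\varrho^\eps$ is locally an $A_2$ weight. Mollifications therefore converge in the weighted Sobolev norm, and we may test the equation with $h$ times the square of a cutoff. With the inequalities of H\"older and Sobolev, this gives
\begin{equation}\label{eq:cacc}
\|(1+|K|)\nabla h\|_{L^s(\Omega_1)}\le C\|\varrho^{\eps/2}\nabla h\|_{L^2(\Omega_1)}\le C\|\varrho^{\eps/2}h\|_{L^2(\Omega_2)}\le C\|h\|_{W^{1,s}(\Omega_2)} .
\end{equation}
The lemma follows, because the equation for $h$ can be written as
\begin{equation}\label{eq:h}
\Delta h=-\eps\big(\diver(K\nabla h)+\nabla\log\mathsf m\cdot(\mathrm{Id}+\eps K)\nabla h\big).\qedhere
\end{equation}
\end{proof}

\section{Existence and uniqueness of the global solutions}\label{sec:global}

Define a vector field on $\Hk$, homogeneous of degree one, by
\begin{equation}\label{eq:F}
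F(a):=-c^{-1}\,\Pi\big(N[\hat a]|_S\big).
\end{equation}

\begin{proposition}\label{prop:red}
For every $a\in\Hk$ there is a unique $u^a\in\Sl$ with $a_{u^a}(0)=a$, and it depends continuously on $a$. If $a\ne0$, then $u^a$ is good at all scales. We have $(u^a)_t=u^{a(t)}$, where
\begin{equation}\label{eq:ode}
\dot a=\eps F_\eps(a),\qquad a(0)=a .
\end{equation}
The field $F_\eps$ has Lipschitz constant at most $C$ and is $C^1$ in $\Hk\setminus\{0\}$. Both $a\mapsto u^a$ and $F_\eps$ commute with multiplication by real numbers and with the action of $O(d)$. Finally, $F_\eps\to F$ in $C^1_{\rm loc}(\Hk\setminus\{0\})$ as $\eps\to0$.
\end{proposition}

\begin{proof}
\emph{Step 1: a priori estimate.} Let $u$ be $p$-harmonic in $\R^d\setminus\{0\}$ with $\|u\|_{2,q}<\infty$. By \eqref{eq:reg}, this includes all $u\in\Sl$. We have $\|\Delta (u_t)\|'_{2,q}\le C|\eps|\|u_t\|_{2,q}$. By Lemma~\ref{lem:lin}, absorption, and \eqref{eq:adot},
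\begin{equation}\label{eq:apriori}
\|u_t-\hat a_u(t)\|_{2,q}+|\dot a_u(t)|\le C|\eps||a_u(t)|\qquad t\in\R .
\end{equation}
Hence $u\in\Sl$, and either $u=0$ or $u$ is good at all scales.

\emph{Step 2: existence.} Fix $a$ and $\kappa>0$. The set $\mathcal K:=\{\|v\|_{2,q}\le2\|\hat a\|_{2,q}\}$ is convex, and it is compact in $C^1_{\rm loc}$. For $v\in\mathcal K$ let $\mathbf n:=\nabla v/(|\nabla v|^2+\kappa)^{1/2}$. By Lemma~\ref{lem:lin} and a Neumann series, the problem
$$\Delta u=-\eps D^2u\,\mathbf n\cdot\mathbf n,\qquad a_u(0)=a$$
has a unique solution $u\in\mathcal K$. By compactness and uniqueness, the map $v\mapsto u$ is continuous in $C^1_{\rm loc}$. The Schauder--Tychonoff theorem gives a fixed point. As $\kappa\to0$, a subsequence of the fixed points converges in $C^1_{\rm loc}$, and weakly in $W^{2,q}_{\rm loc}$, to some $u\in\mathcal K$. We have $a_u(0)=a$, and $\Delta u=-\eps N[u]$ in $\{\nabla u\ne0\}$. So $u$ is $p$-harmonic, and $u\in\Sl$ by Step 1.

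\emph{Step 3: uniqueness.} Let $u,v\in\Sl\setminus\{0\}$, and let $h$ be an $A$-solution with $\|h\|_{1,s}<\infty$. Lemma~\ref{lem:diff}, applied at every scale, gives $\|\Delta h\|'_{1,s}\le C|\eps|\|h\|_{1,s}$. By Lemma~\ref{lem:lin} and \eqref{eq:adot},
\begin{equation}\label{eq:lip}
\|h-\hat a_h(0)\|_{1,s}+|\dot a_h(0)|\le C|\eps||a_h(0)| .
\end{equation}
Taking $h=u-v$ proves uniqueness. Together with \eqref{eq:apriori}, it also shows that $a\mapsto u^a$ is continuous into $C^1_{\rm loc}$ and that $F_\eps(a):=\eps^{-1}\dot a_{u^a}(0)$ is $C$-Lipschitz. Since $\Sl$ is invariant under dilations, $O(d)$ and scalar multiplication, uniqueness gives \eqref{eq:ode} and the symmetries.

\emph{Step 4: differentiability.} Let $a_n\ne a_n'$ both tend to $a\ne0$, with $(a_n-a_n')/|a_n-a_n'|\to b$. By \eqref{eq:lip}, a subsequence of $h_n:=(u^{a_n}-u^{a_n'})/|a_n-a_n'|$ converges weakly in $W^{1,s}_{\rm loc}$ to some $h$ with $\|h\|_{1,s}<\infty$ and $a_h(0)=b$. The corresponding matrices $A_n$ are bounded in $L^{2d}_{\rm loc}$. They tend a.e. to $A=D\mathcal A(\nabla u^a)$, because $\nabla u^a\ne0$ a.e. So they converge in $L^{s/(s-1)}_{\rm loc}$. In view of \eqref{eq:cacc}, $h$ is an $A$-solution. By \eqref{eq:lip} with $u=v=u^a$, it is determined by $b$ and depends linearly on $b$. Thus $F_\eps$ is strictly differentiable at every $a\ne0$, hence $C^1$, and $DF_\eps(a)b=\eps^{-1}\dot a_h(0)$.

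\emph{Step 5: the limit.} Let $\eps\to0$ and $a'\to a\ne0$. By \eqref{eq:apriori}, $u^{a'}\to\hat a$ in $W^{2,q}_{\rm loc}$, so $N[u^{a'}]\to N[\hat a]$ in $L^q_{\rm loc}$. The functions $\eps^{-1}(u^{a'}-\hat a')$ are bounded in $\|\cdot\|_{2,q}$. Any weak limit $w$ satisfies $\Delta w=-N[\hat a]$, hence $\ddot a_w+c\dot a_w=cF(a)$. The growth bound forces $\dot a_w\equiv F(a)$. Therefore $F_\eps(a')\to F(a)$.

Next, let $h$ be the solution from Step 4 for $a'$ and a fixed $b$. By \eqref{eq:lip}, $\eps^{-1}(h-\hat b)$ is bounded in $\|\cdot\|_{1,s}$. In \eqref{eq:h} we have $\mathsf m\to\mathsf m_0:=2|a||x|^{\lambda-1}$ in $C^1_{\rm loc}$, and
$$K\to\log(|\nabla\hat a|/\mathsf m_0)\,\mathrm{Id}+|\nabla\hat a|^{-2}\nabla\hat a\otimes\nabla\hat a$$
a.e., hence in $L^{s/(s-1)}_{\rm loc}$. So $\eps^{-1}\Delta h$ converges in distributions to a limit depending only on $a$ and $b$. By the uniqueness in Lemma~\ref{lem:lin}, $\eps^{-1}(h-\hat b)$ converges weakly, and so $DF_\eps(a')b$ converges. Since $a'\to a$ was arbitrary, $F_\eps$ and $DF_\eps$ converge locally uniformly.
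\end{proof}

\section{The asymptotic of solutions near $\zeta$}\label{sec:asymp}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Part (i) is contained in Proposition~\ref{prop:red}. We prove (ii) for $\zeta=\infty$; for $\zeta=0$ reverse the sign of $t$. Constants depending on $u$ are denoted by $C_u$.

Let $\psi$ be a radial cutoff which equals $1$ near $\infty$ and is supported in the domain of $u$. For large $t$, \eqref{eq:reg} gives $\|\Delta((\psi u)_t)\|'_{2,q}\le C|\eps|\|(\psi u)_t\|_{2,q}+C_ue^{-3t/4}$. Hence
$$\|(\psi u)_t-\hat a_u(t)\|_{2,q}+|\dot a_u(t)|\le C|\eps||a_u(t)|+C_ue^{-3t/4} .$$
If $a_u(t)=O(e^{-t/2})$, we obtain the first alternative. Otherwise $|a_u(t_0)|>e^{-t_0/2}$ for some arbitrarily large $t_0$. As long as $t\ge t_0$ and $|a_u(t)|\ge e^{-t/2}$, we have $|\dot a_u|\le|a_u|/16$. So both inequalities hold for all $t\ge t_0$, the function $u$ is good at these scales, and $C_u^{-1}e^{-t/16}\le|a_u(t)|\le C_ue^{t/16}$.

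For large $T$, let $v^T\in\Sl$ be the solution with $a_{v^T}(T)=a_u(T)$, and let $h:=u-v^T$. By \eqref{eq:apriori}, $|a_{v^T}(t_0)|\le C_ue^{T/8}$. Change $\psi$ so that it vanishes for $\log|x|\le t_0+4$. Lemmas~\ref{lem:diff} and \ref{lem:lin} give, for large $t$,
\begin{equation}\label{eq:loc}
\|(\psi h)_t-\hat a_h(t)\|_{1,s}+|\dot a_h(t)|\le C|\eps||a_h(t)|+C_ue^{T/8}e^{-3t/4} .
\end{equation}
Since $a_h(T)=0$, we get $|a_h(t)|\le C_ue^{-5T/8}$ for $|t-T|\le1$. By \eqref{eq:ode} and Gronwall's inequality,
$$|a_{v^{T+1}}(t)-a_{v^T}(t)|\le C_ue^{-5T/8+C|\eps||t-T|} .$$
So, along integers $T$, the functions $v^T$ converge to some $v\in\Sl$ with $|a_u(t)-a_v(t)|\le C_ue^{-5t/8}$. In particular $v\ne0$. Now \eqref{eq:loc} holds for $h=u-v$ without the factor $e^{T/8}$, and it gives $\|h_t\|_{L^1(\Omega_1)}\le C_ue^{-t/2}|a_v(t)|$. Also $\|h_t\|_{C^1(\Omega_1)}\le C|a_v(t)|$ and $M_v(e^t)\asymp e^{\lambda t}|a_v(t)|$. The interpolation inequality $\|h_t\|_\infty^{d+1}\le C\|h_t\|_{L^1}\|h_t\|_{C^1}^d$ now yields \eqref{eq:principal}.

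If $v'$ also satisfies \eqref{eq:principal}, then $|a_v(t)-a_{v'}(t)|=O(e^{-t/(2d+2)+C|\eps|t})$. Distinct solutions of \eqref{eq:ode} cannot approach each other faster than $e^{-C|\eps|t}$, so $v=v'$.
\end{proof}

\section{The reduced equation on symmetric subspaces}\label{sec:sym}

We now study the field $F$ while $d$ and $k$ vary. We first write it as a Gaussian integral.

\begin{lemma}\label{lem:gauss}
There are constants $\gamma_0$ and $\gamma_1\ne0$, depending on $d$ and $\lambda$, such that for $f,\phi\in\Hk$, $f\ne0$, $k\geq1$,
$$\langle F(f),\phi\rangle=\gamma_0\langle f,\phi\rangle+\gamma_1\,\E\big[(kf\phi-\nabla f\cdot\nabla\phi)L\big],\qquad L:=\log\Big(|\nabla f|^2+(\lambda^2-k^2)\frac{f^2}{|x|^2}\Big).$$
\end{lemma}

\begin{proof}
We have $N[\hat f]=\frac12\nabla\hat f\cdot\nabla\log|\nabla\hat f|^2$. On $S$ this equals $\lambda(\lambda-1)f+\frac12\nabla_Sf\cdot\nabla_SL$. Integrating by parts, first with $\log(e^L+\kappa)$ in place of $L$ and then letting $\kappa\to0$, we get
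$$\int_S\phi\,\nabla_Sf\cdot\nabla_SL=\int_S\big(k(2k+d-2)f\phi-\nabla f\cdot\nabla\phi\big)L .$$
Since $\E|x|^{2k}=(2k+d-2)\E|x|^{2k-2}$, the right-hand side is a positive multiple of the expectation of $(kf\phi-\nabla f\cdot\nabla\phi)L(x/|x|)$. The radial function $L(x)-L(x/|x|)=(2k-2)\log|x|$ contributes a fixed multiple of $\langle f,\phi\rangle$.
\end{proof}

Let $\Sigma_J:=\{\xi\in(0,1)^J:\sum_j\xi_j=1\}$. With a map $g:\Sigma_J\to\R^J$ we associate the function $R_g$ and the vector field $X_g$ on $\Sigma_J$ given by
$$R_g(\xi):=\xi\cdot g(\xi),\qquad (X_g)_j:=\xi_j(g_j-R_g).$$
Adding the same function to all the $g_j$ does not change $X_g$.

\begin{definition}\label{def:att}
Let $X$ be a $C^1$ vector field and $R$ a $C^1$ function on $\Sigma_J$. The pair $(X,R)$ is \emph{attainable} if for every compact $D\subset\Sigma_J$, every $\delta>0$, and all sufficiently large $d$, there are $k\ge2$ and orthonormal $\phi_1,\dots,\phi_J\in\Hk$ such that:
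\begin{enumerate}
\item[(a)] their span $E$ is the fixed space in $\Hk$ of a set of maps $f\mapsto\pm f\circ O$, $O\in O(d)$;
\item[(b)] for each $\lambda\in\{k,2-d-k\}$, in the coordinates $a=|a|\sum_j\sqrt{\xi_j}\,\phi_j$, the equation $\dot a=F(a)$ reads
$$\dot\xi=c_2X'(\xi),\qquad \tfrac{\mathrm d}{\mathrm dt}\log|a|=c_0+c_1R'(\xi),$$
where $c_1c_2\ne0$ and $(X',R')$ is within $\delta$ of $(X,R)$ in $C^1(D)$.
\end{enumerate}
\end{definition}

By (a), $E$ is invariant under $F_\eps$ and $F$. The attainable pairs are closed under $C^1_{\rm loc}$ limits, and under $(X,R)\mapsto(c_2X,c_0+c_1R)$ with $c_1c_2\ne0$.

Let $G'$ be a group of permutations of the coordinates of $y\in\C^{n'}$, and let $m_1,\dots,m_J$ be multi-indices of the same length $|m_j|$. We call the polynomials
$$\rho_j(y):=\mathrm{const}_j\sum_{\gamma\in G'}|y^{\gamma m_j}|^2,\qquad \E\rho_j=1,$$
a \emph{system of densities}. For $\xi\in\Sigma_J$ we put $\rho:=\sum_j\xi_j\rho_j$ and $\varpi_j:=\xi_j\rho_j/\rho$. For a family $\sigma_1,\dots,\sigma_J$ of numbers or vectors we write $\bar\sigma:=\sum_j\varpi_j\sigma_j$. The $\xi$-derivatives of $\varpi$ are bounded uniformly in $y$, locally in $\xi$.

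Let $W_0,\dots,W_n$ be independent standard Gaussian variables. For $\sigma,\sigma'$ in the cube $(0,1/n)^n$ define
$$V(\sigma):=1+\sum_{b=1}^n\sigma_b(W_b^2-1),\qquad \Gamma(\sigma',\sigma):=\E\big[(W_0^2-V(\sigma'))\log(W_0^2+V(\sigma))\big].$$
The function $\Gamma$ is smooth, and it is affine in $\sigma'$.

\begin{lemma}\label{lem:A}
Let $\rho_1,\dots,\rho_J$ be a system of densities, let $\sigma_1,\dots,\sigma_J\in(0,1/n)^n$, and let $g_j:=\E[\rho_j\,\Gamma(\sigma_j,\bar\sigma)]$. Then $(X_g,R_g)$ is attainable.
\end{lemma}

\begin{proof}
\emph{Step 1: the subspace.} Let $\nu\ge2$, and divide the coordinates of $z\in\C^{n\nu}$ into $n$ blocks of size $\nu$. For $\alpha\in\mathbb Z^{n\nu}$ let $z^\alpha$ be the monomial in which a negative exponent $\alpha_l$ stands for $\bar z_l^{|\alpha_l|}$. Let $G''$ be the group acting on $\mathbb Z^{n\nu}$ by permutations within blocks and by sign changes of whole blocks, and put $G:=G''\times G'$. Choose $\mathbf s_1,\dots,\mathbf s_J\in\{\pm1\}^{n\nu}$, and introduce a complex variable $w_{j,\gamma}$ for every $j\le J$ and $\gamma\in G$. Fix any $d\ge2(n\nu+n'+J|G|)$, and write the points of $\R^d$ as $x=(z,y,w,x')$. For a positive integer $M$ put
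$$k:=n\nu M+|m_1|+1,\qquad \phi_j:=\mathrm{const}_j\,\operatorname{Re}\sum_{\gamma\in G}\bar w_{j,\gamma}\,z^{M\gamma\mathbf s_j}\,y^{\gamma m_j} .$$
No monomial contains a variable together with its conjugate, so $\phi_j\in\Hk$. The $\phi_j$ are orthogonal, and we normalize them. They are fixed by the following maps:
\begin{itemize}
\item independent rotations of the coordinates of $z$ and $y$, each $w_{j,\gamma}$ being rotated like the monomial that multiplies $\bar w_{j,\gamma}$;
\item $f\mapsto-f(z,y,-w,x')$;
\item simultaneous conjugation of $z$, $y$ and $w$;
\item for $\gamma_0\in G$, the permutation and partial conjugation of variables which takes the term $(j,\gamma)$ to the term $(j,\gamma_0\gamma)$.
\end{itemize}

Conversely, let $f\in\Hk$ be fixed by these maps. Each of its monomials has odd degree in $(w,\bar w)$. So the rotation weight of its $(z,y)$-part is an integer combination of the vectors $(M\gamma\mathbf s_j,\gamma m_j)$ whose coefficients have an odd sum. Every $z$-entry of this weight is an odd multiple of $M$, and the sum of the $y$-entries is an odd multiple of $|m_1|$. Hence the $(z,y)$-part has degree at least $k-1$. It follows that the monomial is linear in $(w,\bar w)$, and that it is one of those in some $\phi_j$. The last two symmetries show that $f\in\operatorname{span}\{\phi_j\}$. This proves (a).

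\emph{Step 2: the limit $M\to\infty$, with $\nu$ and $d$ fixed.} Let $\Theta:=\mathrm{const}\prod_l|z_l|^M$ with $\E\Theta^2=1$, and let $\E':=\E[\Theta^2\,\cdot\,]$. Let $\tilde w_{j,\gamma}$ be $\bar w_{j,\gamma}$ times the phase of $z^{M\gamma\mathbf s_j}y^{\gamma m_j}$. Under $\E'$ the variables $\tilde w$ and $y$ are standard Gaussian, and $z,y,\tilde w$ are independent. Let $\alpha_{j,\gamma}:=\mathrm{const}_j|y^{\gamma m_j}|$, normalized by $\sum_\gamma\alpha_{j,\gamma}^2=\rho_j$, and put
$$Z_j:=\sum_\gamma\alpha_{j,\gamma}\operatorname{Re}\tilde w_{j,\gamma},\qquad Y_j:=(n\nu)^{-1/2}\sum_\gamma\alpha_{j,\gamma}(\operatorname{Im}\tilde w_{j,\gamma})\,\gamma\mathbf s_j .$$
Then $\phi_j=\Theta Z_j$. Consider the vectors
$$\Xi_j:=(2/k)^{1/2}\,\Theta^{-1}\big(\nabla\phi_j,\ (\lambda^2-k^2)^{1/2}\phi_j/|x|\big).$$
Put $t_l:=2M^2/(k|z_l|^2)$. The radial and angular components of $\Xi_j$ in the $z_l$-plane are $\sqrt{t_l}\,Z_j$ and $-\sqrt{n\nu t_l}\,(Y_j)_l$. Under $\E'$ the variable $|z_l|^2/2$ has the Gamma distribution with parameter $M+1$. So $t_l\to1/(n\nu)$ and $1/t_l\to n\nu$ in every $L^r$, $r<\infty$. The other components of $\Xi_j$ tend to $0$ in every such $L^r$; for the last one we use $\lambda^2-k^2=O(k)$ and $|x|\ge|z_1|$.

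Let $f,Z,Y,\Xi$ be the sums of $\phi_j,Z_j,Y_j,\Xi_j$ with coefficients $\sqrt{\xi_j}$. In Lemma~\ref{lem:gauss} we have $L=\log(k\Theta^2/2)+\log|\Xi|^2$. By Gaussian integration by parts, the first summand contributes
$$\E[\phi_j\nabla f\cdot\nabla\log\Theta^2]=\E'\Big[ZZ_j\sum_l2M^2|z_l|^{-2}\Big]=n\nu M\sqrt{\xi_j}\,.$$
Therefore $\langle F(f),\phi_j\rangle=\sqrt{\xi_j}\,(\gamma_0'+\gamma_1'g_j^M)$, with constants $\gamma_0'$ and $\gamma_1'\ne0$, where
$$g_j^M:=\xi_j^{-1/2}\,\E'\big[(2ZZ_j-\Xi\cdot\Xi_j)\log|\Xi|^2\big].$$
So $\dot a=F(a)$ has the form in (b), with $(X',R')=(X_{g^M},R_{g^M})$.

We have $t_1Z^2\le|\Xi|^2$ and $t_1Z_j^2\le|\Xi_j|^2$. Hence, locally in $\xi$, the integrand and its $\xi$-gradient are bounded by a constant times $(1+1/t_1)(1+|\log|\Xi||)\sum_i|\Xi_i|^2$. This is bounded in $L^2$ as $M\to\infty$, because $\log Z^2$ has all moments: $Z/\sqrt\rho$ is standard Gaussian and $\rho$ is a nonzero polynomial. By uniform integrability,
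\begin{equation}\label{eq:ginf}
g_j^M\longrightarrow\xi_j^{-1/2}\,\E\big[(ZZ_j-Y\cdot Y_j)\log(Z^2+|Y|^2)\big]\qquad\text{in }C^1_{\rm loc}(\Sigma_J).
\end{equation}

\emph{Step 3: the limit $\nu\to\infty$.} Given $y$, all the $Z_j$ and $Y_j$ are independent and Gaussian. The variance of $Z_j$ is $\rho_j$. The covariance of $Y_j$ is $\rho_j/(n\nu)$ times the average of $\gamma\mathbf s_j\otimes\gamma\mathbf s_j$ over $G''$, and it is block diagonal. Let $\sigma^\nu_{j,b}$ be $1/n$ times the square of the mean of $\mathbf s_j$ over the block $b$. In this block the covariance has the eigenvalue $\rho_j\sigma^\nu_{j,b}$ on constant vectors, and $\rho_j(1/n-\sigma^\nu_{j,b})/(\nu-1)$ on their orthogonal complement.

In \eqref{eq:ginf} we may replace $Z_j$ by $\E[Z_j\,|\,y,Z]=\sqrt{\xi_j}\,\rho_jZ/\rho$, and treat $Y_j$ in the same way on each of these common eigenspaces. The limit in \eqref{eq:ginf} becomes $\E[\rho_j\Gamma_\nu(\sigma_j^\nu,\overline{\sigma^\nu})]$, where $\Gamma_\nu$ is defined like $\Gamma$, with $V$ replaced by
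$$V_\nu(\sigma):=\sum_b\big(\sigma_bW_b^2+(1/n-\sigma_b)U_b\big).$$
Here the $U_b$ are averages of the squares of $\nu-1$ further independent standard Gaussian variables. The term $\log\rho$ has dropped out because $W_0^2-V_\nu(\sigma')$ has mean zero.

As $\nu\to\infty$ we have $U_b\to1$ in every $L^r$, $r<\infty$. On compact subsets of the cube, $|\nabla_\sigma V_\nu|/V_\nu$ is bounded. Hence $\Gamma_\nu\to\Gamma$ in $C^1_{\rm loc}$. We can choose the $\mathbf s_j$ so that $\sigma_j^\nu\to\sigma_j$. Choosing $\nu$, then $d$, and then $M$, we obtain (b).
\end{proof}

The next lemma is the reason why the reduced equation can have recurrent dynamics.

\begin{lemma}\label{lem:indep}
Let $\sigma\in(0,1/n)^n$ have first two coordinates distinct. Then the differentials $\ell_1:=\partial_{\sigma'}\Gamma$ and $\ell_2:=\partial_\sigma\Gamma$ at the point $(\sigma,\sigma)$ are linearly independent.
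\end{lemma}

\begin{proof}
Let $Q:=W_0^2+V(\sigma)$ and $\mathcal L(t):=\E e^{-tQ}$. We use the identities $\E[(W_b^2-1)\psi]=\E[W_b\,\partial_{W_b}\psi]$, $Q^{-1}=\int_0^\infty e^{-tQ}\dd t$ and $Q^{-2}=\int_0^\infty te^{-tQ}\dd t$. They give
\begin{align*}
\ell_{1,b}&=-\E[(W_b^2-1)\log Q]=-2\sigma_b\,\E\frac{W_b^2}Q=-2\sigma_b\int_0^\infty\frac{\mathcal L(t)}{1+2t\sigma_b}\dd t,\\
\ell_{2,b}&=\E\Big[(W_b^2-1)\Big(\frac{2W_0^2}Q-1\Big)\Big]=-4\sigma_b\,\E\frac{W_0^2W_b^2}{Q^2}=-2\sigma_b\int_0^\infty\frac{2t}{1+2t}\,\frac{\mathcal L(t)}{1+2t\sigma_b}\dd t .
\end{align*}
Thus $\ell_{2,b}/\ell_{1,b}$ is the mean of the strictly increasing function $2t/(1+2t)$ for the probability density proportional to $\mathcal L(t)/(1+2t\sigma_b)$. The quotient of the densities for $b=1$ and $b=2$ is strictly monotone. By Chebyshev's integral inequality the two means are different.
\end{proof}

\begin{lemma}\label{lem:B}
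Let $\Lambda$ be a symmetric nonnegative definite $J\times J$ matrix. There is a quadratic form $\mathcal Q$ on $\R^J$ such that for every system of densities and every $\tau\in\R^J$ the pair $(X_g,R_g)$ is attainable, where
$$g_j:=\E\big[\rho_j\big(\bar\tau-(\Lambda\varpi)_j+\mathcal Q(\varpi)\big)\big].$$
\end{lemma}

\begin{proof}
Take $n=J+2$ and $\sigma$ as in Lemma~\ref{lem:indep}. The mixed Hessian of $-\Gamma$ at $(\sigma,\sigma)$ is the positive definite matrix with entries $\E[(W_b^2-1)(W_{b'}^2-1)/Q]$. In the $J$-dimensional space $\ker\ell_1\cap\ker\ell_2$ choose $\eta_1,\dots,\eta_J$ whose Gram matrix for this inner product is $\Lambda$. Choose also $\eta_0$ with $\ell_1\eta_0=0$ and $\ell_2\eta_0=1$. Apply Lemma~\ref{lem:A} to the points $\sigma_j:=\sigma+\delta\eta_j+\delta^2\tau_j\eta_0$. By Taylor's formula,
$$\Gamma(\sigma_j,\bar\sigma)=\Gamma(\sigma,\sigma)+\delta^2\big(\bar\tau-(\Lambda\varpi)_j+\mathcal Q(\varpi)\big)+O(\delta^3),\qquad \mathcal Q(\varpi):=\tfrac12\partial_\sigma^2\Gamma\,[\bar\eta,\bar\eta].$$
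The remainder is $O(\delta^3)$ in $C^1$, as a function of $\varpi$ on the closed simplex. Subtract the constant, divide by $\delta^2$, and let $\delta\to0$.
\end{proof}

We now choose densities which are almost equal, except on rare events. The effects of different events will then add up. For $B\subset\{1,\dots,J\}$ let $\xi(B):=\sum_{j\in B}\xi_j$.

\begin{proposition}\label{prop:model}
Let $\Lambda$ and $\tau$ be as in Lemma~\ref{lem:B}, and let $B_1,\dots,B_L$ be nonempty subsets of $\{1,\dots,J\}$. Put
\begin{equation}\label{eq:model}
g:=g^0-\Lambda\xi,\qquad g^0_j:=\sum_{l:\,j\in B_l}\xi(B_l)^{-1/2}\sum_{i\in B_l}(\tau_i-\tau\cdot\xi)\,\xi_i .
\end{equation}
Then the pair $(X_g,\tau\cdot\xi)$ is attainable.
\end{proposition}

\begin{proof}
Use complex variables $(y_{l,i},y'_{l,i})$ with $l\le L$ and $i\le N$, and let $G'$ permute these pairs for each fixed $l$. Let $y^{m_j}$ be the monomial $\prod_{l,i}y_{l,i}^2$, with $y_{l,1}$ replaced by $y'_{l,1}$ whenever $j\in B_l$. Let $\mathbb P^*$ be the probability measure whose Gaussian density $\rho_*$ is proportional to $\prod|y_{l,i}|^4$, and let $\E^*$ be its expectation. Under $\mathbb P^*$ the variables $r_{l,i}:=|y'_{l,i}/y_{l,i}|^4$ are independent, with
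$$\mathbb P^*(r_{l,i}>t)=(1+\sqrt t\,)^{-3},\qquad \E^*r_{l,i}=1 .$$
Put $T_l:=N^{-1}\sum_ir_{l,i}-1$. Then $\rho_j=\rho_*\beta_j$, where $\beta_j:=\prod_{l:\,j\in B_l}(1+T_l)$. With $\beta:=\sum_j\xi_j\beta_j$ we have
\begin{equation}\label{eq:psi}
\E[\rho_j\bar\tau]=\tau\cdot\xi+\sum_i\tau_i\xi_i\,\E^*\Psi_{ij}(T),\qquad \Psi_{ij}:=\frac{(\beta_i-\beta)(\beta_j-\beta)}\beta .
\end{equation}

For every $t>0$,
\begin{equation}\label{eq:tail}
\sqrt N\,\mathbb P^*(|T_l|>t)\le Ct^{-3/2},\qquad \sqrt N\,\mathbb P^*(T_l<-t)\to0,\qquad \sqrt N\,\mathbb P^*(T_l>t)\to t^{-3/2},
\end{equation}
with an absolute constant $C$, the limits being as $N\to\infty$. The first statement follows by truncating the $r_{l,i}$ at $Nt$ and using Chebyshev's inequality. The second is Chernoff's bound for nonnegative variables. The third then follows from Heyde's theorem \cite{Hey} for variables attracted to a stable law, which here says that $\mathbb P^*(|T_l|>t)$ is asymptotic to $N\,\mathbb P^*(|r_{l,1}-1|>Nt)$.

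Locally uniformly in $\xi$, the function $\Psi_{ij}(T)$ and its derivatives along $\Sigma_J$ are continuous in $T$, are $O(|T|^2)$ near $T=0$, and are $O(\prod_l(1+|T_l|))$ everywhere. Fix a small $\kappa>0$, and split $\sqrt N\,\E^*\Psi_{ij}$ according to the number of $l$ with $|T_l|>\kappa$. By \eqref{eq:tail} and independence, the event with no such $l$ contributes $O(\sqrt\kappa)$, and the event with at least two contributes $O_\kappa(N^{-1/2})$. If there is exactly one such $l$, the other variables are independent of $T_l$ and tend to $0$ in $L^1$. Letting $N\to\infty$ and then $\kappa\to0$, we obtain, in $C^1_{\rm loc}(\Sigma_J)$,
$$\sqrt N\,\E^*\Psi_{ij}\longrightarrow\sum_l\big(\mathbf 1_{B_l}(i)-\xi(B_l)\big)\big(\mathbf 1_{B_l}(j)-\xi(B_l)\big)\int_0^\infty\frac{t^2}{1+t\xi(B_l)}\,\frac32\,t^{-5/2}\dd t .$$
The last integral equals $\frac{3\pi}2\xi(B_l)^{-1/2}$.

Let $g^N$ be the map of Lemma~\ref{lem:B}, with $\tau$ replaced by $c_N\tau$, where $c_N:=2\sqrt N/(3\pi)$. Since $\beta_j\to1$ in $L^1(\mathbb P^*)$, its last two terms tend to $-(\Lambda\xi)_j+\mathcal Q(\xi)$ in $C^1_{\rm loc}$. By \eqref{eq:psi}, $g_j^N-c_N\,\tau\cdot\xi$ tends to $g_j$ plus a function independent of $j$. Hence $(X_{g^N},R_{g^N}/c_N)\to(X_g,\tau\cdot\xi)$ in $C^1_{\rm loc}$.
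\end{proof}

\section{Proof of Theorem~\ref{thm:univ}}\label{sec:univ}

A closed invariant $C^1$ submanifold of a flow is \emph{normally attracting} if the linearized flow contracts the normal bundle exponentially, and at a faster rate than it contracts any tangent vector. We use two classical theorems.
\begin{enumerate}
\item[(P1)] If a vector field has such a submanifold, then every sufficiently $C^1$-close field has one which is $C^1$-close to it \cite{Fen1,HPS}.
\item[(P2)] Consider a smooth system $\dot\omega=f_1(\omega,\eta)$, $\dot\eta=\kappa f_2(\omega,\eta)+f_3(\omega,\eta)$, where $f_2(\omega,0)=0$ and $\partial_\eta f_2(\omega,0)$ is negative definite. Over a given compact domain, and for large $\kappa$, it has a locally invariant graph $\eta=\eta_\kappa(\omega)$. Moreover, $\eta_\kappa\to0$ in $C^2$, and the normal rate of contraction tends to infinity, as $\kappa\to\infty$ \cite{Fen2}.
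\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:univ}]
\emph{Step 1: embedding.} Embed $\M$ in a Euclidean space, with $R$ as the first coordinate. After an affine map, $\M$ lies in a simplex $\Sigma_n$ with coordinates $\omega$, and $\omega_1=b_0+b_1R$ on $\M$ with constants $b_0$ and $b_1>0$. Extend $X$ to a smooth field on $\Sigma_n$ for which $\M$ is normally attracting. To do so, take any extension and, in a tubular neighborhood, subtract a large multiple of the radial field of the fibers. The extended field has the form $X_H$, with $H_i:=X_i/\omega_i$. Fix a compact convex neighborhood $D\subset\Sigma_n$ of $\M$.

\emph{Step 2: a dense family of fields.} For rational vectors $\mu\in(\frac14,\frac34)^n$ and $\mu'\in(-\frac14,\frac14)^n$ put
$$H^{\mu,\mu'}(\omega):=(\mu'\cdot\omega)(\mu\cdot\omega)^{-1/2}\mu=2(\mu'\cdot\omega)\,\nabla_\omega(\mu\cdot\omega)^{1/2} .$$
Let $\mathcal C$ be the closure in $C^1(D;\R^n)$ of the finite sums of these maps and of the maps $\psi(\omega)\mathbf 1$, where $\psi\in C^1(D)$ and $\mathbf 1=(1,\dots,1)$. Since $H^{\mu,\mu'}$ is linear in $\mu'$, $\mathcal C$ is a linear space. By continuity it contains $\omega_i\nabla(\mu\cdot\omega)^{1/2}$ for all real $\mu\in(\frac14,\frac34)^n$. Apply $\partial_\mu^\alpha$ at $\mu=\frac12\mathbf 1$. Modulo multiples of $\mathbf 1$, the result is a nonzero multiple of $\omega_i\nabla\omega^\alpha$, which therefore lies in $\mathcal C$. Summing over $i$ gives $\nabla\omega^\alpha\in\mathcal C$. Hence $\mathcal C$ contains $\nabla(\omega_i\omega^\alpha)-\omega_i\nabla\omega^\alpha$, which is $\omega^\alpha$ times the $i$-th basis vector. So $\mathcal C=C^1(D;\R^n)$.

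We can thus choose $(\mu_l,\mu_l')$, $l\le L$, so that for $H':=\sum_lH^{\mu_l,\mu_l'}$ the field $X_{H'}$ is as close as we wish to $X_H$ in $C^1(D)$.

\emph{Step 3: a slow manifold.} Let $N$ be a common denominator of all the $\mu_l$ and $\mu_l'$. Apply Proposition~\ref{prop:model} with the index set $\{1,\dots,n\}\times\{1,\dots,N\}\times\{+,-\}$, so that $J=2nN$. The indices $j$ with first entry $i(j)=i$ form the $i$-th \emph{group}. Let $P$ be the orthogonal projection of $\R^J$ onto the vectors having mean zero in each group. For parameters $\vartheta,\kappa>0$, take
$$\Lambda:=\kappa P,\qquad \tau_{(i,\cdot,\pm)}:=\pm1+\vartheta\,\mathbf 1_{\{i=1\}},$$
and let $B_l$ contain exactly $N(\mu_{l,i}\pm\mu'_{l,i})$ indices of the form $(i,\cdot,\pm)$.

Introduce coordinates $(\omega,\eta)\in\Sigma_n\times P\R^J$ on $\Sigma_J$ by requiring $\xi$ to be proportional to $(\omega_{i(j)}e^{\eta_j})_j$. In these coordinates the equation $\dot\xi=X_g(\xi)$ reads
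\begin{equation}\label{eq:slow}
\dot\omega_i=\omega_i\big(H''_i-\omega\cdot H''\big),\qquad \dot\eta=-\kappa P\xi+Pg^0 ,
\end{equation}
where $H''_i(\omega,\eta)$ is the mean of $g^0$ over the $i$-th group. Note that $H''$ does not depend on $\kappa$.

On $\{\eta=0\}$ we have $\xi_j=\omega_{i(j)}/(2N)$. So $P\xi=0$ there, and $\partial_\eta(P\xi)$ is multiplication by $\xi$, which is positive definite. Also, on this set,
$$\tau\cdot\xi=\vartheta\omega_1,\qquad \xi(B_l)=\mu_l\cdot\omega,\qquad \sum_{j\in B_l}\tau_j\xi_j=\mu_l'\cdot\omega+\vartheta\mu_{l,1}\omega_1 .$$
The mean of $\mathbf 1_{B_l}$ over the $i$-th group is $\mu_{l,i}$. Therefore $H''(\cdot,0)=H'+O(\vartheta)$ in $C^1(D)$.

Fix $\vartheta$ small, and then $\kappa$ large. By (P2), system \eqref{eq:slow} has a locally invariant graph over $D$ on which the field is $C^1$-close to $X_H$. By (P1), this graph contains an invariant manifold $C^1$-close to $\M\times\{0\}$, which is normally attracting within the graph. The rates along the graph stay bounded as $\kappa\to\infty$, so this manifold is normally attracting in $\Sigma_J$.

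Identify the manifold with $\M$ by the smooth map $\mathrm{pr}$ which sends $(\omega,\eta)$ to the point of $\M$ nearest to $\omega$. The induced field is the restriction of $D\mathrm{pr}\cdot X_g$, which does not depend on $\kappa$, and it is as $C^1$-close to $X$ as we wish. Likewise, the restriction of $\vartheta^{-1}\tau\cdot\xi$ is as $C^1$-close to $b_0+b_1R$ as we wish.

\emph{Step 4: back to the $p$-Laplacian.} The pair $(X_g,\tau\cdot\xi)$ is now fixed, and it is attainable. Apply Definition~\ref{def:att} on a compact neighborhood of the invariant manifold, with a sufficiently small error. This gives $d_0$ and, for each $d\ge d_0$, a degree $k$ and a space $E$. By Proposition~\ref{prop:red}, $E$ is invariant under $F_\eps$, and for small $|\eps|$ property (b) holds for $F_\eps$ with twice that error. By (P1) the invariant manifold persists. Parametrize it as $\xi(\theta)$, $\theta\in\M$, by inverting $\mathrm{pr}$. On it, \eqref{eq:ode} takes the form
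$$\dot\theta=c_2\tilde X(\theta),\qquad \lambda+\tfrac{\mathrm d}{\mathrm dt}\log|a|=c_0+c_1\tilde R(\theta),$$
with new constants satisfying $c_1c_2\ne0$, and with $\tilde X,\tilde R$ within $\delta$ of $X,R$ in $C^1$.

Let $u^\theta:=u^a$ for $a=\sum_j\sqrt{\xi_j(\theta)}\,\phi_j$. These vectors $a$ are pairwise nonproportional, and so are the functions $u^\theta$. Finally, \eqref{eq:univ} is the identity $(u^a)_t=u^{a(t)}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $(\M,X)$ be the suspension, with return time $1$, of Smale's horseshoe diffeomorphism of the two-sphere. The points of the horseshoe are coded by sequences $\sigma\in\{\pm1\}^{\mathbb Z}$. Choose a smooth function $R$ whose integral along the orbit, from the point with code $\sigma$ to its first return, equals $\sigma_0$. Apply Theorem~\ref{thm:univ} with a small $\delta$. This determines $d_0$, $k$ and $\eps_0$.

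Hyperbolic sets are structurally stable, and the conjugacy is H\"older continuous and close to the identity \cite[Sections 18.2 and 19.1]{KH}. So the return map of $\tilde X$ has a horseshoe with a H\"older coding $\sigma\mapsto\theta_\sigma$. Let $t_n=t_n(\sigma)$, with $t_0=0$, be the successive return times of $\theta_\sigma$. For small $\delta$ the field $\tilde X$ has no zeros, and
$$|t_{n+1}-t_n-1|\le\tfrac1{10},\qquad \Big|\int_{t_n}^{t_{n+1}}\tilde R(\varphi_t\theta_\sigma)\dd t-\sigma_n\Big|\le\tfrac1{10}\,.$$

Put $I:=[c_0-|c_1|/2,\,c_0+|c_1|/2]$. Given $\Phi$ with $\Phi'\in I$, define $\psi$ by
$$\Phi(t)=\Phi(0)+c_0t+\frac{c_1}{c_2}\psi(c_2t),$$
so that $\psi(0)=0$ and $|\psi'|\le\frac12$. Let
$$D_n(\sigma):=\int_0^{t_n}\tilde R(\varphi_t\theta_\sigma)\dd t-\psi(t_n).$$
Then $0\le\sigma_n(D_{n+1}-D_n)\le2$. Suppose that two sequences agree in the places $0,\dots,n-1$. For $0\le i<n$, the distance between their $i$-th return points is exponentially small in $\min\{i,n-i\}$. The return time, and the integral of $\tilde R$ up to that time, are Lipschitz functions of the point. So the two values of $D_n$ differ by at most a constant $C_0$, independent of $n$.

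Choose $\sigma_0,\sigma_1,\dots$ inductively, as follows. Extend $\sigma_0,\dots,\sigma_{n-1}$ in any way to a sequence $\sigma'$. Put $\sigma_n:=-1$ if $D_n(\sigma')\ge0$, and $\sigma_n:=1$ otherwise. For the resulting sequence, whatever its negative entries are, $D_{n+1}\le D_n$ when $D_n>C_0$, and $D_{n+1}\ge D_n$ when $D_n<-C_0$. Hence $|D_n|\le C_0+2$ for all $n\ge0$. The entries $\sigma_{-1},\sigma_{-2},\dots$ are chosen in the same way, going backward and with the signs reversed.

For $\theta=\theta_\sigma$, the exponent in \eqref{eq:univ} is therefore $\Phi(t)+O(1)$. By compactness, $M_{u^{\theta'}}(1)\asymp1$ for $\theta'\in\M$. So $u:=u^\theta$ satisfies $M_u(e^t)\asymp e^{\Phi(t)}$. Taking $\Phi$ linear and recalling that $u\in\Sl$, we see that $I\subset[\lambda-\frac12,\lambda+\frac12]$.

By \eqref{eq:univ} and compactness, every blow-up of $u$ is a positive multiple of some $u^{\theta'}$. If it were homogeneous, then \eqref{eq:univ} and nonproportionality would make $\theta'$ a zero of $\tilde X$, which is impossible. Finally, if $\lambda=k\ge2$, then $u=O(|x|^{3/2})$ and, by \eqref{eq:reg}, $\nabla u=O(|x|^{1/2})$ near the origin. Hence $u$ is $p$-harmonic across it.
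\end{proof}

\section{Applications and conjectures}\label{sec:app}

We first list some consequences of Theorem~\ref{thm:main}.

\begin{corollary}\label{cor:orders}
Let $d$, $k$ and $p$ be as in Theorem~\ref{thm:main}, and let $I$ be the interval corresponding to $\lambda=2-d-k$.
\begin{enumerate}
\item[(i)] For every $\alpha\in I$ there is a $p$-harmonic function in $\R^d\setminus\{0\}$ with $M_u(r)\asymp r^\alpha$.
\item[(ii)] For all $\alpha<\alpha'$ in $I$ there is a $p$-harmonic function in $\R^d\setminus\{0\}$ for which $\log M_u(r)/\log r$ has lower limit $\alpha$ and upper limit $\alpha'$, both as $r\to0$ and as $r\to\infty$.
\item[(iii)] There is a positive $p$-harmonic function $v$ in an exterior domain which tends to $1$ at infinity, and such that $v-1$ has no order and no homogeneous blow-up there.
\end{enumerate}
Statements (i) and (ii) also hold for entire $p$-harmonic functions, with the interval corresponding to $\lambda=k$.
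\end{corollary}

\begin{proof}
For (i) take $\Phi(t)=\alpha t$. For (ii) let $\Phi'$ alternate between $\alpha$ and $\alpha'$ on the sets $n!\le|t|<(n+1)!$. For (iii) add $1$ to the function from (ii).
\end{proof}

Part (iii) concerns the case $p<d$, $\zeta=\infty$ of \cite{FP}, where positive solutions are shown to have a finite limit. Even without a potential, the next term in the asymptotics need not be homogeneous.

Other choices of the flow in Theorem~\ref{thm:univ} give other kinds of singularities.

\begin{corollary}
Let $n\ge2$. If $d$ is large and $p\ne2$ is close enough to $2$, then there are $p$-harmonic functions $u$ and $v$ in $\R^d\setminus\{0\}$, unbounded near $0$ and bounded there by a power of $|x|$, such that:
\begin{enumerate}
\item[(i)] $u$ is not homogeneous, but $u(r_0x)=r_0^\alpha u(x)$ for some $r_0>1$ and $\alpha<0$;
\item[(ii)] the set of blow-ups of $v$ at $0$ is homeomorphic to a closed manifold of dimension $n+1$.
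\end{enumerate}
\end{corollary}

\begin{proof}
Take $\lambda=2-d-k$. For (i) use a nonvanishing field on the circle. For (ii) use the suspension of a hyperbolic automorphism of the $n$-torus. By structural stability, $\tilde X$ has an orbit both of whose halves are dense. If $\theta$ lies on this orbit, the blow-ups of $u^\theta$ are exactly the functions $u^{\theta'}/M_{u^{\theta'}}(1)$, $\theta'\in\M$.
\end{proof}

We used the large dimension to isolate subspaces on which $F$ can be computed, and the closeness of $p$ to $2$ to reduce \eqref{eq:pl} to an ordinary differential equation. We expect that neither restriction is needed for the phenomenon itself.

\begin{conjecture}\label{conj}
For every $d\ge3$ and every $p\in(1,\infty)\setminus\{2\}$, the set of orders of isolated singularities of $p$-harmonic functions in $\R^d$ contains an interval.
\end{conjecture}

\end{document}
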